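\documentclass[11pt,a4paper]{article}
\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage{lmodern}
\usepackage[margin=27mm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{microtype,enumitem}
\usepackage{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newcommand{\F}{\mathbb F_q}
\newcommand{\K}{\mathbb K}
\newcommand{\PP}{\mathbb P}
\newcommand{\OO}{\mathcal O}
\newcommand{\PG}{\operatorname{PG}}
\setlist[enumerate]{itemsep=3pt,topsep=5pt}
\title{The MDS conjecture in dimension up to $cq$\\over fields of odd order $q$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle
\vspace{-1.5em}
\begin{abstract}
Let $q$ be an odd prime power. We prove that, for an absolute constant
$c>0$ and $3\le k\le cq$, every arc of $\PG(k-1,q)$ has at most $q+1$
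points, with equality only for normal rational curves. Thus the MDS
conjecture holds for a positive proportion of all dimensions over every
large field of odd order. The earlier ranges known to us are
$k=O(\sqrt{pq})$, where $p$ is the characteristic. More generally, an
arc with more than $q+k-1-c\min\{k\sqrt q,q\}$ points lies on a normal
rational curve. The proof resembles Csajb\'ok's centroid method for the
direction problem: the centroid of a bisecant of a large
planar arc is shown to be a rational function of the line, of small
degree. We also use Segre's envelope and the St\"ohr--Voloch bound.
\end{abstract}

\section{Introduction}
Let $q$ be a power of an odd prime $p$. An \emph{arc} of $\PG(k-1,q)$ is
a set of at least $k$ points, no $k$ of which lie in a hyperplane. The
coordinate vectors of an arc with $n$ points are the columns of a
generator matrix of a linear \emph{maximum distance separable} (MDS)
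code of length $n$ and dimension $k$, and every such code with $k\ge2$
arises in this way. For $k\le q$, the basic example is
\[
\{(1:u:\dots:u^{k-1}):u\in\F\}\cup\{(0:\dots:0:1)\}.
\]
Its projective images are the \emph{normal rational curves}. They
correspond to generalized Reed--Solomon codes, and for $k=3$ they are
the nondegenerate conics.

For odd $q$, the \emph{MDS conjecture} states that an arc of
$\PG(k-1,q)$ with $2\le k\le q$ has at most $q+1$ points. It goes back to
questions asked by Segre in 1955 \cite{Segre55b}.

\begin{theorem}\label{thm:main}
There is an absolute constant $c_1>0$ such that, if $q$ is odd and
$3\le k\le c_1q$, then every arc of $\PG(k-1,q)$ with at least $q+1$
points is a normal rational curve. Consequently the MDS conjecture holds
for odd $q$ whenever
\[
\min\{k,\,q+2-k\}\le c_1q.
\]
\end{theorem}

\begin{theorem}\label{thm:stability}
There is an absolute constant $c_0>0$ such that, if $q$ is odd, $k\ge3$,
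and $S$ is an arc of $\PG(k-1,q)$ with
\[
|S|>q+k-1-c_0\min\{k\sqrt q,\,q\},
\]
then $S$ is contained in a normal rational curve.
\end{theorem}

For $k=3$, Theorem~\ref{thm:stability} is due to Segre \cite{Segre67}.
There the order $\sqrt q$ cannot be improved in general, since planes of
square order $q>9$ contain complete arcs with $q-\sqrt q+1$ points
\cite{FHT}. The new feature is that the permitted deficiency grows in
proportion to $k$ until it reaches a constant multiple of $q$.

The constants produced by the proof are very small, and we have not
computed them. We do not prove the whole MDS conjecture: even $q$ and
the middle range $c_1q<k<q+2-c_1q$ are not covered.

\subsection*{Historical background}
Segre \cite{Segre55a} proved that a planar arc with $q+1$ points is a
conic when $q$ is odd. He later showed that the tangents of any planar
arc belong to an algebraic envelope, and applied the Hasse--Weil bound
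to it \cite{Segre67}. By projection to planes, Thas \cite{Thas} obtained
the conclusion of Theorem~\ref{thm:main} for $k$ up to about
$\sqrt q/4$; see also Kaneta and Maruta \cite{KM}.

Better planar bounds led to better ranges. Using the theory of St\"ohr
and Voloch \cite{SV}, Voloch reached about $q/45$ for prime $q$
\cite{Voloch90} and about $\sqrt{pq}/4$ for the other nonsquare orders
\cite{Voloch91}. Hirschfeld and Korchm\'aros \cite{HK} reached about
$\sqrt q/2$ for $p\ge5$. For odd square $q$, Ball and Lavrauw \cite{BL}
proved the conjecture for $k\le\sqrt q-\sqrt q/p+2$. The arcs of
\cite{FHT} show that, for square $q$, an argument that only applies a
planar bound to each projection must stop near $\sqrt q$.

By a different method, Ball \cite{Ball} proved the conjecture for
$k\le p$, which settles it over prime fields. Ball and De Beule
\cite{BDB} extended this to $k\le2p-2$. The survey \cite{BLsurvey} gives
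a full account. To our knowledge, no range linear in $q$ was known for
any infinite family of nonprime fields.

\subsection*{Outline of the proof}
The plan resembles that of Csajb\'ok's classification of the functions
determining $(q+3)/2$ directions \cite{Csajbok}. He differentiates the
R\'edei polynomial to show that the centroids of the intersections with
parallel lines vary linearly. Exchanging the two points on each bisecant
is then an algebraic involution, and it fixes the points of tangency. A
coincidence lemma makes this involution a symmetry of the whole set. Two
such symmetries cannot share an axis, and this restricts the tangents.

Our proof has analogous steps for arcs, with rational maps of small degree in
place of affine maps. The gradient of the R\'edei polynomial of a planar
arc gives Segre's envelope, whose squarefree part selects the
\emph{essential tangents} (Lemma~\ref{lem:envelope}). The main work is to
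show that the two points on a bisecant are the roots of a quadratic
equation whose coefficients have small degree in the line
(Proposition~\ref{prop:planar}). We first find an equation of bounded
order (Lemma~\ref{lem:interpolation}), then show that it is inseparable
(Lemma~\ref{lem:inseparable}), and finally reduce its order to two
(Section~\ref{sec:two}). The involution exchanging the roots has its
fixed points at the essential tangents. A coincidence argument
(Lemma~\ref{lem:coincidence}) lifts it from a planar projection to an arc
of $\PG(3,q)$. It follows that a tangent plane is rarely essential for
two different projections (Proposition~\ref{prop:space}). Counting
tangent hyperplanes then proves both theorems.

Several techniques are borrowed. Lifting tangencies to a threefold and
interpolating there is in the spirit of Ellenberg, Solymosi, and Zahl
\cite{ESZ}, with multiplicities as in Stepanov's method.
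Lemma~\ref{lem:inseparable} is a form of the derivative argument for
lacunary polynomials of R\'edei and Blokhuis \cite{Blokhuis}.
Lemma~\ref{lem:coincidence} follows the bivariate degree test of
Polishchuk and Spielman \cite{PS}. Osculating conics of the envelope were
used in \cite{Voloch90,Voloch91,HK}. Apart from textbook algebraic
geometry, the only result used without proof is the St\"ohr--Voloch
bound, which is stated before Lemma~\ref{lem:conic}.

\section{The R\'edei polynomial and essential tangents}\label{sec:frame}
Let $S$ be an arc of $\PG(k-1,q)$, where $k\ge3$, and define $t$ by
\[
|S|=q+k-1-t.
\]
Any $k-2$ points of $S$ lie in exactly $t$ hyperplanes containing no
further point of $S$. These are the \emph{tangent} hyperplanes. For
$A\subseteq S$ with $|A|\le k-3$, let $S/A$ be the projection of
$S\setminus A$ from the span of $A$. It is an arc with the same $t$.

Until the proofs of the two theorems in Section~\ref{sec:end}, we assume
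\begin{equation}\label{eq:range}
t\le cq,
\end{equation}
where $c>0$ is a sufficiently small absolute constant. The constants
implied by $O(\cdot)$ and $\gg$ are absolute and do not depend on $c$.
Thus a quantity that is $O(t)$ is smaller than any prescribed fraction
of $q$. Lemma~\ref{lem:envelope} gives $t\ge1$, so $q\ge1/c$ is large.

In Sections~\ref{sec:frame}--\ref{sec:two} the arc is planar, and
$n=|S|=q+2-t$. Forms and curves are taken over the algebraic closure
$\K$ of $\F$, and powers of vectors are taken coordinatewise. Fix a
vector in $\F^3$ for each $P\in S$. Lines have coordinates
$x=(x_1,x_2,x_3)$, and the lines through $P$ form the line
\[
P^*=\{x:P\cdot x=0\}
\]
of the dual plane. The bisecant $PQ$ is the point $P^*\cap Q^*$. No three
of the lines $P^*$, $P\in S$, are concurrent, and a tangent of $S$ lies on
only one of them. Forms of equal degree are compared at a point by
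evaluating them at the same vector.

\begin{lemma}\label{lem:glue}
Let $S'\subseteq S$. For each $P\in S'$, let $H_P$ be a form of degree
$m$ on $P^*$, and suppose that $H_P=H_Q$ at $PQ$ for all distinct
$P,Q\in S'$. Then some ternary form of degree $m$ restricts to $H_P$ on
$P^*$ for every $P\in S'$.
\end{lemma}
\begin{proof}
Suppose that $H$ has the required restrictions for $P_1,\dots,P_j$, and
let $P$ be a further point. On $P^*$, the form $H_P-H$ vanishes at the $j$
distinct points $PP_i$. It is therefore the restriction of a multiple of
$\prod_{i\le j}(P_i\cdot x)$. Add this multiple to $H$ and continue.
\end{proof}

\begin{lemma}[cf.~Segre \cite{Segre55a,Segre67}]\label{lem:envelope}
There are an integer $\tau$ with $1\le\tau\le t$, a squarefree ternary
form $E$ of degree $2\tau$, and forms $U_P$ of degree $\tau$ on the lines
$P^*$, $P\in S$, such that
\begin{equation}\label{eq:sign}
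E=U_P^2\ \text{ on }P^*,\qquad U_P=-U_Q\ne0\ \text{ at }PQ.
\end{equation}
The zeros of $U_P$ are $\tau$ distinct tangents of $S$ through $P$.
\end{lemma}
\begin{proof}
Consider the R\'edei polynomial $R(x)=\prod_{P\in S}(P\cdot x)$. On $P^*$,
both $x$ and $x^q$ are orthogonal to $P$, so
\[
x\times x^q=M_P(x)\,P,\qquad \nabla R=\prod_{Q\ne P}(Q\cdot x)\,P,
\]
where $M_P$ has degree $q+1$ and vanishes simply at the $\F$-points of
$P^*$. Hence
\begin{equation}\label{eq:gradient}
x\times x^q=T_P\,\nabla R\quad\text{on }P^*,
\end{equation}
where $T_P$ has degree $t$ and vanishes at the $t$ tangents through $P$.

A linear change of coordinates over $\F$ multiplies all the $T_P$ by the
same constant. To compare $T_P$ and $T_Q$, we may thus take $P=(1,0,0)$
and $Q=(0,1,0)$, so that $R=x_1x_2R_0$. Then \eqref{eq:gradient} gives
\[
T_PR_0=x_3^{q-1}-x_2^{q-1}\ \text{ on }P^*,\qquad
T_QR_0=x_1^{q-1}-x_3^{q-1}\ \text{ on }Q^*.
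\]
Therefore $T_P=-T_Q\ne0$ at $PQ$.

By Lemma~\ref{lem:glue}, the forms $T_P^2$ are the restrictions of one
form of degree $2t$. Write it as $EH^2$ with $E$ squarefree, and put
$U_P=T_P/H$ on $P^*$. Since $U_P^2=E$ there, $U_P$ is a form, and it divides
$T_P$. This proves \eqref{eq:sign}. Finally $\tau\ne0$, because three nonzero
constants cannot be pairwise opposite in odd characteristic.
\end{proof}

Since $2t<n$, the form $E$ is determined up to a scalar. We call the zeros
of $U_P$ the \emph{essential tangents} at $P$.

\section{Webs with many base points}
A \emph{flag} is a pair $(\xi,x)$ consisting of a point and a line with
$\xi\cdot x=0$. The ring $\K[\xi,x]/(\xi\cdot x)$ is a unique factorization
domain, being the coordinate ring of a quadric of rank six. A \emph{web}
of type $(h,l)$ is a nonzero element of this ring that is homogeneous of
degree $h$ in $\xi$ and of degree $l$ in $x$. We call $h$ its
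\emph{order}. Together with zero, the webs of type $(h,l)$ form a vector
space of dimension
\begin{equation}\label{eq:dimension}
\binom{h+2}2\binom{l+2}2-\binom{h+1}2\binom{l+1}2
=\frac{(h+1)(l+1)(h+l+2)}2.
\end{equation}
A point $P$ is a \emph{base point} of $W$ if $W(P,x)=0$ for all
$x\in P^*$. A base point of a product is a base point of some factor.

\begin{lemma}\label{lem:bezout}
Coprime webs of types $(h,l)$ and $(h',l')$ have at most $hh'+hl'+h'l$
common base points.
\end{lemma}
\begin{proof}
On the threefold of flags, let $A$ and $B$ be the hyperplane classes in
$\xi$ and $x$. Then $A^3=B^3=0$ and $A^2B=AB^2=1$. The two webs cut out a
curve whose degree with respect to $B$ is
$(hA+lB)(h'A+l'B)B=hh'+hl'+h'l$. Each common base point $P$ gives a
component $\{P\}\times P^*$ of degree one, and every component has
nonnegative degree.
\end{proof}

\begin{lemma}\label{lem:inseparable}
Let $W$ be an irreducible web of type $(h,l)$ with $l\ge1$. There are a
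power $\rho\ge1$ of $p$ and a bihomogeneous polynomial $W_1(\xi,y)$ such
that $W=W_1(\xi,x^\rho)$ and $W$ has at most $h^2+2hl+\rho l$ base points.
\end{lemma}
\begin{proof}
Take a representation $W=W_1(\xi,x^\rho)$ with $\rho$ maximal. For
$a\in\K^3$, the coefficient of $u^\rho$ in $W(\xi,x+u\,\xi\times a)$ is
\[
W_a=(\xi\times a)^\rho\cdot(\nabla_yW_1)(\xi,x^\rho).
\]
If $W_a\ne0$, it is a web of type $(h+\rho,l-\rho)$, and hence is coprime
to $W$. Every base point of $W$ is a base point of $W_a$, so
Lemma~\ref{lem:bezout} gives the stated bound.

Suppose that $W_a=0$ for every $a$. For each $\xi$, the restriction of
$W_1(\xi,\cdot)$ to the line $\xi^\rho\cdot y=0$ is then a binary form
with zero gradient, so it is a $p$th power. Put $\sigma=p\rho$. The
restriction of $W(\xi,\cdot)$ to $\xi\cdot x=0$ is thus a $\sigma$th power
for every $\xi$, and $l=j\sigma$ for some integer $j$. The $\sigma$th powers
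of degree $l$ on these lines form a vector bundle $\mathcal B$ on the
$\xi$-plane, and $W$ is a section of $\mathcal B(h)$. There is an exact
sequence
\[
0\longrightarrow\K[y]_{j-1}\otimes\OO(h-\sigma)
\xrightarrow{\ \xi^\sigma\cdot y\ }\K[y]_j\otimes\OO(h)
\xrightarrow{\ y=x^\sigma\ }\mathcal B(h)\longrightarrow0,
\]
where $\K[y]_j$ is the space of ternary forms of degree $j$. Line bundles
on $\PP^2$ have no first cohomology, so the section lifts. This means that
$W=W_2(\xi,x^\sigma)$ for a polynomial $W_2$, contrary to the choice of $\rho$.
\end{proof}

Fix an irreducible component $C$ of the curve $E=0$, with equation $G=0$
and degree $d\le2\tau$. A \emph{contact point} is a point of $C$ that is
nonsingular on $E=0$ and lies on $P^*$ for some $P\in S$. By
Lemma~\ref{lem:envelope}, it is an $\F$-point, the point $P$ is unique, and
$P^*$ meets $C$ there with multiplicity exactly two. In particular,
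$\nabla G$ is a nonzero multiple of $P$ at this point.

Each $P^*$ meets $C$ in at least $d/2$ distinct points, and at most
$2\tau d$ points of $C$ are singular on $E=0$. Hence there are at least
\begin{equation}\label{eq:contacts}
(n/2-2\tau)d
\end{equation}
contact points. It follows that $d\ge2$. It also follows that $C$ is
defined over $\F$, since it shares more than $d^2$ points with its
Frobenius conjugate. Call $P\in S$ \emph{regular} if $P^*$ contains at
least $d/4$ contact points. At most $8\tau$ points of $S$ are not regular.

\begin{lemma}\label{lem:interpolation}
There is a web of type $(120,20d)$ having every regular point as a base
point.
\end{lemma}
\begin{proof}
Choose $a\in\K^3$ with $a\cdot x\ne0$ at every contact point $x$. We
require that, for $0\le j<100$, the coefficient of $u^j$ in
\[
W\bigl(\nabla G(x),\,x+u\,\nabla G(x)\times a\bigr)
\]
be divisible by $G$. By Euler's identity, this depends only on the class
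of $W$ modulo $\xi\cdot x$. Each coefficient is a form of degree less than
$240d$, and forms of a given degree $D$ span a space of dimension at most
$d(D+1)$ modulo $G$. So we have imposed at most $24000d^2$ linear
conditions. By \eqref{eq:dimension}, the available dimension exceeds
$24200d^2$, and there is a nonzero solution $W$.

Let $x_0\in P^*$ be a contact point. The vectors $x_0$ and $P\times a$
span $P^*$, so the restriction of $W(P,\cdot)$ to $P^*$ has a zero of
multiplicity at least $100$ at $x_0$. If $P$ is regular, this form of degree
$20d$ has at least $25d$ zeros, and so it vanishes identically.
\end{proof}

\section{Osculating conics and reduction to order two}\label{sec:two}
The web of Lemma~\ref{lem:interpolation} has at most $120$ irreducible
factors of positive order. Its factors of order zero have at most $20d$
base points in total. We may therefore fix an irreducible web $W$, of type
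$(h,l)$ with $1\le h\le120$ and $l\le20d$, having at least $n/200$ regular
base points. Our aim is to prove that $h=2$ when $d\ge3$.

If $l\ge1$, Lemma~\ref{lem:inseparable} gives
\begin{equation}\label{eq:rho}
W=W_1(\xi,x^\rho),\qquad \rho\gg q/d,\qquad e:=l/\rho=O(d^2/q).
\end{equation}
Since $\rho\le l\le20d$, it also gives
\begin{equation}\label{eq:sqrt}
d\gg\sqrt q\qquad\text{if }l\ge1.
\end{equation}
If $l=0$, then \eqref{eq:rho} holds with $\rho=q$ and $e=0$. By
\eqref{eq:range}, we may assume in both cases that $\rho$ is larger, and
$e/d$ is smaller, than any prescribed positive absolute constant.

\begin{lemma}\label{lem:base}
The form $W(\nabla G,x)$ vanishes on $C$, and every regular point is a base
point of $W$. Moreover, all but $O(d^2)$ contact points $x_0\in P^*$ satisfy
\begin{equation}\label{eq:simple}
(\nabla_\xi W_1)(P,x_0^\rho)\ne0.
\end{equation}
\end{lemma}
\begin{proof}
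The form $W(\nabla G,x)$ has degree at most $140d$ and vanishes at $nd/800$
or more contact points. By B\'ezout's theorem it vanishes on $C$.

Let $J(\xi,y)$ be any bihomogeneous polynomial of degree $e$ in $y$ such that
$J(\nabla G,x^\rho)$ vanishes on $C$. On $P^*$, the form $J(P,x^\rho)$ is the
$\rho$th power of a form of degree $e<d/4$, and it vanishes at the contact
points. Hence it vanishes identically on $P^*$ for every regular $P$.
Taking $J=W_1$ proves the assertion on base points.

Some derivative $J=\partial W_1/\partial\xi_i$ is nonzero, as otherwise $W$
would be a $p$th power. Since $h<\rho$, it is not divisible by the
irreducible polynomial $\xi^\rho\cdot y$. So $J(\xi,x^\rho)$ is a web. It has
order $h-1$ and is therefore coprime to $W$. By Lemma~\ref{lem:bezout} and
the preceding paragraph, $J(\nabla G,x^\rho)$ does not vanish on $C$. Its
degree is $O(d)$, so it has $O(d^2)$ zeros there.
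\end{proof}

We use the following result of St\"ohr and Voloch
\cite[Section~1, Proposition~2.1, Theorem~2.13]{SV}. Let $X$ be a nonsingular,
absolutely irreducible projective curve of genus $g$ over $\F$. Consider a
base-point-free linear system on $X$, defined over $\F$, of degree $D$ and
dimension $r$, with order sequence $\varepsilon_0<\dots<\varepsilon_r$. Every
point of $X$ has multiplicity at least $\varepsilon_r$ in some divisor of the
system, and
\begin{equation}\label{eq:SV}
r\,|X(\F)|\le(\nu_1+\dots+\nu_{r-1})(2g-2)+(q+r)D,
\end{equation}
where the Frobenius orders $\nu_i$ are among the $\varepsilon_i$. From now on,
$g$ denotes the genus of the normalization $\widetilde C$ of $C$.

\begin{lemma}\label{lem:conic}
Let $d\ge3$, and let $x_0\in P^*$ be a contact point. Then
$W_1(\xi,x_0^\rho)$ is divisible by the equation of a nondegenerate conic
that passes through $P$ and has tangent line $x_0$ there.
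\end{lemma}
\begin{proof}
Apply \eqref{eq:SV} to the system cut on $\widetilde C$ by conics, for which
$r=5$ and $D=2d$. Using \eqref{eq:contacts} and $2g-2\le d^2$, we obtain
\[
5(n/2-2\tau)\le4\varepsilon_5d+2(q+5).
\]
Thus $\varepsilon_5\gg q/d$, and we may assume that
$\min\{\rho,\varepsilon_5-1\}>240$. Let $\Gamma$ be a conic meeting $C$ at
$x_0$ with multiplicity at least $\varepsilon_5$. It is nondegenerate, because
no line meets $C$ at $x_0$ with multiplicity greater than two.

In affine coordinates centred at $x_0$, write $C$ and $\Gamma$ as graphs of
power series in $u$. These series agree modulo $u^{\varepsilon_5}$. So the
coordinate vectors $\xi_C(u)$ and $\xi_\Gamma(u)$ of their tangent lines agree
modulo $u^{\varepsilon_5-1}$. If $x(u)$ is the parametrization of $C$, then
$x(u)^\rho\equiv x_0^\rho\pmod{u^\rho}$, and $W_1(\xi_C(u),x(u)^\rho)=0$ by
Lemma~\ref{lem:base}. Hence $W_1(\xi_\Gamma(u),x_0^\rho)$ vanishes to order
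greater than $240\ge2h$.

As $p$ is odd, $\xi_\Gamma(u)$ is a regular parametrization of the dual conic of
$\Gamma$ at $P$. This conic is nondegenerate and has tangent $x_0$ at $P$. By
B\'ezout's theorem, its equation divides $W_1(\xi,x_0^\rho)$.
\end{proof}

\begin{lemma}\label{lem:genus}
If $l\ge1$, then $g\ge\kappa d^2$, where $\kappa=10^{-3}$.
\end{lemma}
\begin{proof}
By \eqref{eq:sqrt}, $d$ is large. Choose a regular $P$ such that
\eqref{eq:simple} holds at some contact point on $P^*$. On $P^*$, the vector
$v(x)=(\nabla_\xi W_1)(P,x^\rho)$ is nonzero and its entries are $p$th powers.
It is therefore not identically proportional to $x$. By Lemma~\ref{lem:conic},
$x\times v(x)$ vanishes at every contact point on $P^*$. Hence
\begin{equation}\label{eq:lower}
l+1\ge d/4.
\end{equation}

The coordinates of $x\times\mathrm dx$ are sections of a line bundle of degree
$d^*=2g-2+2d$ on $\widetilde C$. Put $l'=\lfloor d/10\rfloor$. The substitution
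$\xi=x\times\mathrm dx$ sends webs of type $(40,l')$ to a space of dimension at
most $40d^*+l'd+1$. By \eqref{eq:dimension}, these webs span a space of dimension
greater than $d^2/5+1$. If $d^*\le d^2/400$, one of them is sent to zero. It
vanishes at $(P,x_0)$ for every contact point $x_0\in P^*$, and $l'<d/4$, so every
regular point is one of its base points. By Lemma~\ref{lem:bezout} it is a multiple
of $W$. Then $l\le d/10$, contrary to \eqref{eq:lower}. Thus $d^*>d^2/400$, which
gives the assertion.
\end{proof}

\begin{lemma}\label{lem:order}
If $d\ge3$, then $h=2$.
\end{lemma}
\begin{proof}
If $l=0$, then $W$ is an irreducible form in $\xi$, and Lemma~\ref{lem:conic}
applies directly. Let $l\ge1$. Taking $\rho$th roots of the coefficients of $W_1$
gives an irreducible polynomial $V(\eta,x)$ of bidegree $(h,e)$ with
\[
V(\eta,x)^\rho=W_1(\eta^\rho,x^\rho).
\]
Fix an affine chart of the dual plane containing all contact points, and use it
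to regard forms in $x$ as elements of the function field $\mathbb L$ of that plane.

\smallskip
\emph{Step 1: $V$ is a product of conics.}
The ternary forms of degree $h$ having a quadratic factor form a closed cone. It
comes from a projective morphism over $\mathbb Z$, and $h\le120$, so it is defined by
equations of degree $O(1)$ in every characteristic. Substituting the coefficients of
$V(\cdot,x)$ into these equations gives forms of degree $O(e)<d$ in $x$. By
Lemma~\ref{lem:conic} they vanish at all contact points, hence on $C$, hence
identically. So $V$ has a quadratic factor over $\overline{\mathbb L}$.

Over $\mathbb L$, the polynomial $V$ is irreducible and has a nonzero partial
derivative in $\eta$. Its absolutely irreducible factors are therefore distinct,
conjugate, and defined over a separable extension. They are not linear. Otherwise
every nonzero specialization $V(\cdot,x_0)$ would be a product of linear forms,
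contrary to \eqref{eq:simple} and Lemma~\ref{lem:conic}. Thus
\[
V=\Theta_1\cdots\Theta_r,\qquad h=2r,
\]
where the $\Theta_i$ define distinct conjugate conics.

Choose linear functionals $\alpha,\beta$ on quadratic forms, with coefficients in
$\K$, such that the ratios $z_i=\alpha(\Theta_i)/\beta(\Theta_i)$ are defined and
distinct. Up to a scalar, $\Theta_i$ is then defined over $\mathbb L(z_i)$. The
polynomial
\[
F(Z)=\prod_{i=1}^r\bigl(\beta(\Theta_i)Z-\alpha(\Theta_i)\bigr)=F_rZ^r+\dots+F_0
\]
has coefficients in $\mathbb L$ and is irreducible over $\mathbb L$. For a valuation
$\omega$ trivial on $\K$, let $\omega$ of a polynomial be the least value on its
coefficients. Gauss's lemma gives $\omega(F)\ge\sum_i\omega(\Theta_i)=\omega(V)$. Apply
this to the order along each curve of the plane, including the line at infinity. It
shows that the $F_j$ are given by forms of degree $e$. We must prove that $r=1$.

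\smallskip
\emph{Step 2: a common root along $C$ and its tangent lines.}
Call a contact point \emph{good} if it satisfies \eqref{eq:simple} and neither $F_r$
nor the discriminant of $F$ vanishes there. These two forms are nonzero and have degree
$O(e)<d$. Hence all but $O(d^2)$ contact points are good.

Let $P$ be regular, let $x_0\in P^*$ be good, and let $\widehat\OO$ be the completed
local ring of the dual plane at $x_0$. By Hensel's lemma, the roots $z_i$ may be taken
in $\widehat\OO$. As this ring is factorial, we may scale the $\Theta_i$ to have
coefficients in $\widehat\OO$ and product $V$. By \eqref{eq:simple}, exactly one factor,
say $\Theta_1$, vanishes at $(P^{1/\rho},x_0)$. By Lemma~\ref{lem:conic}, it is
nondegenerate at $x_0$.

Let $X$ be $P^*$ or $C$, and put $\eta_X=P^{1/\rho}$ or $\eta_X=(\nabla G)^{1/\rho}$,
respectively. By Lemma~\ref{lem:base}, $V(\eta_X,x)=0$ along $X$. The factors other than
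$\Theta_1$ do not vanish at $(P^{1/\rho},x_0)$, so $\Theta_1(\eta_X)=0$ along $X$.
Thus, over the algebraic closure of the function field $\K(X)$, the restriction of
$\Theta_1$ defines the unique component of $V=0$ through $\eta_X$. This description
does not involve $x_0$. The point $\eta_X$ is purely inseparable over $\K(X)$, so the
component, and with it $z_1|_X$, is fixed by every automorphism over $\K(X)$. As a simple
root of $F|_X$, the element $z_1|_X$ is also separable. It therefore belongs to $\K(X)$.

We have obtained roots $z_C\in\K(C)$ and $z_P\in\K(P^*)$ of the restrictions of $F$. At
every good point of $P^*$, they are restrictions of one element of $\widehat\OO$. By
integrality, $F_rz_P$ is a form of degree $e$ on $P^*$, and $F_rz_C$ is a section of
$\OO(e)$ on $\widetilde C$.

\smallskip
\emph{Step 3: the root is rational.}
Put $\mu=\lfloor(1-\kappa/4)d\rfloor$; we may assume $e\le\kappa d/4$. Pairs of forms
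$(b_0,b_1)$ of degrees $\mu$ and $\mu-e$ form a space of dimension at least
\[
(\mu-e+1)(\mu-e+2)>(1-\kappa)d^2+1.
\]
The Riemann--Roch theorem, Clifford's theorem, and Lemma~\ref{lem:genus} give
\[
h^0\bigl(\widetilde C,\OO(\mu)\bigr)\le\max\{\mu d/2,\ \mu d-g\}+1\le(1-\kappa)d^2+1.
\]
So some nonzero pair satisfies $b_0+b_1F_rz_C=0$. Here $b_1\ne0$, because $\mu<d$.

For all but $O(\tau)$ points $P\in S$, the line $P^*$ contains more than
$(1/2-\kappa/8)d\ge\mu/2$ good points. At each of these, $b_0+b_1F_rz_1\in\widehat\OO$ is
divisible by $G$, and $G$ has a double zero on $P^*$. The form $b_0+b_1F_rz_P$ of degree
$\mu$ thus has more than $\mu$ zeros, and it vanishes. Consequently the resultant of $F$
and $b_0+b_1F_rZ$ with respect to $Z$ vanishes on $n-O(\tau)$ lines. Its degree is $O(d)$,
so it is zero. Since $F$ is irreducible over $\mathbb L$, we conclude that $r=1$.
\end{proof}

Call an injective function $f:S\to\K$ \emph{$m$-quadratic} if there are forms
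$a_0,a_1,a_2$ of equal degree at most $m$, not all zero, such that
\begin{equation}\label{eq:quadratic}
a_2f(P)^2+a_1f(P)+a_0=0\quad\text{on }P^*,\text{ for every }P\in S.
\end{equation}
On a bisecant $PQ$ with $a_2\ne0$, the centroid $(f(P)+f(Q))/2$ is then the value of
the single rational function $-a_1/(2a_2)$.

\begin{proposition}\label{prop:planar}
Let $\lambda_0,\lambda_1\in\K^3$ be such that
$f(P)=(\lambda_1\cdot P)/(\lambda_0\cdot P)$ is defined and injective on $S$. Then $f$ is
$50\tau$-quadratic. Moreover, either $S$ lies on a conic or $\tau\gg\sqrt q$.
\end{proposition}
\begin{proof}
There is an irreducible web $W$ of type $(2,l)$, with $l\le40\tau$, having all regular
points as base points. For $d\ge3$ this follows from Lemmas~\ref{lem:base}
and~\ref{lem:order}. For $d=2$, take the equation of the dual conic of $C$, with $l=0$.

The polynomial $W\bigl(x\times(\lambda_1-Z\lambda_0),x\bigr)$ has degree at most two in $Z$
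and degree $l+2$ in $x$. It is nonzero, since the flags at which $W$ is evaluated are dense
among all flags. If $x\in P^*$ and $Z=f(P)$, the cross product is a multiple of $P$. So
\eqref{eq:quadratic} holds for every regular $P$. Multiplying by $P\cdot x$ for each of the
at most $8\tau$ other points proves the first assertion.

If $l\ge1$, then $\tau\gg\sqrt q$ by \eqref{eq:sqrt}. If $l=0$, then all but $8\tau$ points
of $S$ lie on a nondegenerate conic, which must be defined over $\F$. An $\F$-point off this
conic lies on at least $(q-1)/2$ of its secants. An arc containing such a point has at most
$(q+3)/2$ points on the conic. Hence the conic contains $S$.
\end{proof}

\section{Centroid involutions and arcs in three-space}
Let $S$ still be planar, and let $f:S\to\K$ be injective. An \emph{$m$-interpolant} of $f$
at $P\in S$ is a rational function $\phi$ of degree at most $m$ on $P^*$ such that
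\[
\phi(PQ)=f(Q)\quad\text{for all but at most $m$ points }Q\in S\setminus\{P\}.
\]
Two $m$-interpolants at $P$ coincide if $4m<n-1$.

\begin{lemma}\label{lem:coincidence}
Let $m$ be a positive integer. If $f$ has $m$-interpolants at $24m$ points of $S$, then
$f$ is $12m$-quadratic.
\end{lemma}
\begin{proof}
Triples of forms of degree $10m$ have $\frac32(10m+1)(10m+2)$ coefficients. Imposing
\eqref{eq:quadratic} at $15m$ chosen points gives $15m(10m+1)$ linear conditions, so there
is a nonzero solution.

Let $\phi=\beta/\alpha$, in lowest terms, be one of the $24m$ given interpolants, say at $P$.
The form $a_2\beta^2+a_1\alpha\beta+a_0\alpha^2$ on $P^*$ has degree at most $12m$. It
vanishes at $PQ$ for at least $14m-1$ of the chosen points $Q$, so it is zero.

Say that $P$ \emph{misses} $Q\ne P$ if its interpolant does not take the value $f(Q)$ at
$PQ$. At most $2m$ points are missed by $12m$ or more of the given points. For any other
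$Q\in S$, the form $a_2f(Q)^2+a_1f(Q)+a_0$ has at least $12m$ zeros on $Q^*$, and so vanishes
there. Multiply the $a_i$ by $Q\cdot x$ for each of the remaining points $Q$.
\end{proof}

The next lemma describes the involution that exchanges the two roots of
\eqref{eq:quadratic}.

\begin{lemma}\label{lem:involution}
Suppose that $f$ is $m$-quadratic, where $m\le q/10$. Then the following hold.
\begin{enumerate}[label=(\roman*)]
\item One has $\tau\le m$.
\item The function $f$ has a $2m$-interpolant $\phi_P$ at every $P\in S$.
\item There are at most $2m^2$ pairs $(P,x)$ such that $x$ is an essential tangent at $P$
and $\phi_P(x)\ne f(P)$.
\end{enumerate}
\end{lemma}
\begin{proof}
Divide $a_0,a_1,a_2$ by their greatest common divisor. Equation~\eqref{eq:quadratic} still
holds for $P$ in a set $S'$ with $|S\setminus S'|\le m$. The $a_i$ now have at most $m^2$
common zeros, and at most $m$ on any line. Put $\Delta=a_1^2-4a_0a_2$, and for $P\in S'$ put
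$\delta_P=2a_2f(P)+a_1$ on $P^*$. Then $\Delta=\delta_P^2$ on $P^*$.

For distinct $P,Q\in S'$, the polynomial $a_2Z^2+a_1Z+a_0$ equals $a_2(Z-f(P))(Z-f(Q))$ at
$PQ$. Hence
\[
\delta_P=a_2\bigl(f(P)-f(Q)\bigr)=-\delta_Q\quad\text{at }PQ.
\]
This value is nonzero unless $PQ$ is a common zero of the $a_i$. So $\Delta\ne0$, and $a_2$
does not vanish identically on $P^*$ for $P\in S'$.

By \eqref{eq:sign}, the products $\delta_PU_P$, $P\in S'$, agree at the bisecants.
Lemma~\ref{lem:glue} extends them to a form $H$. The form $H^2-\Delta E$ vanishes on
$|S'|>2m+2\tau$ lines, so it is zero. Since $E$ is squarefree, $H=E\Psi$ for a form $\Psi$,
and
\[
\Delta=E\Psi^2,\qquad \delta_P=U_P\Psi\quad(P\in S').
\]
This proves (i).

Let $P\in S$ and $Q\in S'\setminus\{P\}$. At $PQ$ we have
$2a_2f(Q)+a_1=U_Q\Psi=-U_P\Psi$. Thus
\[
\phi_P=-\frac{a_1+U_P\Psi}{2a_2}
\]
is a $2m$-interpolant, provided that $a_2$ does not vanish identically on $P^*$. If it
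does, then $a_1f(Q)+a_0=0$ at all these points $PQ$. In that case $a_1$ does not vanish
identically on $P^*$, and we take $\phi_P=-a_0/a_1$. This proves (ii).

For $P\in S'$, the formula reads $\phi_P=f(P)-U_P\Psi/a_2$. Let $x$ be an essential tangent
at $P$. If $a_2(x)\ne0$, then $\phi_P(x)=f(P)$. If $a_2(x)=0$, then $\delta_P(x)=0$ and
\eqref{eq:quadratic} show that $x$ is a common zero of the $a_i$. This accounts for at most
$m^2$ pairs. The points outside $S'$ account for at most $m\tau\le m^2$ more, proving (iii).
\end{proof}

Now let $S$ be an arc of $\PG(3,q)$ with $q+3-t$ points. For $P\in S$, let $\tau_P$ be the
value of $\tau$ for the planar arc $S/P$. The essential tangents of $S/P$ at the image of $Q$
correspond to a set $X_{P,Q}$ of $\tau_P$ tangent planes through the line $PQ$. Both
$X_{P,Q}$ and $X_{Q,P}$ lie in the pencil with axis $PQ$. We show that they seldom meet.

\begin{proposition}\label{prop:space}
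For an arc $S$ of $\PG(3,q)$ satisfying \eqref{eq:range},
\[
\sum_{\substack{P,Q\in S\\P\ne Q}}\frac{|X_{P,Q}\cap X_{Q,P}|}{\tau_P\tau_Q}=O(q).
\]
\end{proposition}
\begin{proof}
Let $f$ be a ratio of two linear forms on $\K^4$ that is defined and injective on $S$. It
gives an injective function on each $S/P$. The pencil of planes through $PQ$ is both the
pencil of lines through $Q$ in $S/P$ and the pencil of lines through $P$ in $S/Q$. An
interpolant on it means the same thing in both arcs.

We first show that $f$ has an $O(\tau_P+\tau_Q)$-interpolant $\phi_{PQ}=\phi_{QP}$ on this
pencil. Apply Proposition~\ref{prop:planar} and Lemma~\ref{lem:involution}(ii) to two general
affine coordinates on the plane of $S/P$. It follows that every ratio of linear forms
defined on $S/P\setminus\{Q\}$ agrees, with $O(\tau_P)$ exceptions, with a rational function of
degree $O(\tau_P)$ on the pencil. The same holds with $P$ and $Q$ exchanged. Choose
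coordinates $u_1,\dots,u_4$ over $\K$ with $P=(0,0,0,1)$, $Q=(0,0,1,0)$, and $u_1\ne0$ on
the rest of $S$. Then $u_2/u_1$ and $u_3/u_1$ come from $S/P$, and $u_4/u_1$ comes from
$S/Q$. As $f$ is a fractional linear function of these three ratios, the claim follows.

Fix an absolute integer $C_1$ such that $\phi_{PQ}$ is always a
$C_1\max\{\tau_P,\tau_Q\}$-interpolant, and put $C_2=576C_1$. Every interpolant below has
parameter $O(t)$, so by uniqueness it equals the corresponding $\phi_{PQ}$. Let $s$ be the
least positive integer for which
\[
S_0=\{Q\in S:\tau_Q\le s\}
\]
has more than $C_2s$ points. By \eqref{eq:range}, it exists and $s\le t$.

For $Q\in S_0$, Lemma~\ref{lem:coincidence} shows that $f$ is $12C_1s$-quadratic on $S/Q$.
By Lemma~\ref{lem:involution}(ii), $\phi_{PQ}$ is then a $24C_1s$-interpolant for every
$P\ne Q$. Now fix any $P\in S$ and use the points $Q\in S_0\setminus\{P\}$ in
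Lemma~\ref{lem:coincidence}. We find that $f$ is $288C_1s$-quadratic on $S/P$. By
Lemma~\ref{lem:involution}(iii), for each $P$ we have
\begin{equation}\label{eq:fixed}
\phi_{PQ}(x)=f(Q)
\end{equation}
for all but $O(s^2)$ pairs $(Q,x)$ with $x\in X_{P,Q}$.

Since $f(P)\ne f(Q)$, a plane $x\in X_{P,Q}\cap X_{Q,P}$ violates either \eqref{eq:fixed} or
the same equation with $P$ and $Q$ exchanged. Hence
\[
\sum_{P\ne Q}|X_{P,Q}\cap X_{Q,P}|=O(qs^2).
\]
So the pairs with $\tau_P,\tau_Q\ge s$ contribute $O(q)$ to the sum in the statement. For the
other pairs we may assume by symmetry that $\tau_Q\le\min\{\tau_P,s-1\}$. Each such term is at
most $1/\tau_P$. By the minimality of $s$, there are at most $C_2\tau_P$ choices of $Q$ for a
given $P$. These pairs also contribute $O(q)$.
\end{proof}

\section{Completion}\label{sec:end}
The following lemma is well known. We include the proof by Cauchy matrices.

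\begin{lemma}[cf.~\cite{KM,RL}]\label{lem:projection}
Let $k\ge4$, and let $S$ be an arc of $\PG(k-1,q)$ with at least $k+2$ points. If $S$ does
not lie on a normal rational curve, then $S/P$ lies on one for at most one $P\in S$.
\end{lemma}
\begin{proof}
Take any $k$ points of $S$ as a basis. The other points have nonzero coordinates. Let $M$ be
the matrix whose columns are their coordinatewise inverses. Since $S$ is an arc, all
$2\times2$ minors of $M$ are nonzero. Coordinatewise inversion takes the normal rational
curves through the basis points to the lines that meet the coordinate hyperplanes in $k$
distinct points. Hence $S$ lies on a normal rational curve if and only if $M$ has rank two.

Projection from a basis point deletes a row of $M$. If deleting the first row and deleting
the second row both leave rank two, then all rows lie in the span of the third and fourth.
In that case $M$ has rank two.
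\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:stability}]
Suppose that $S$ does not lie on a normal rational curve. We must show that
$t\gg\min\{k\sqrt q,q\}$. Taking $c_0\le c$, we may assume \eqref{eq:range}.

Put $b=k-2$, and choose an ordered set $B$ of $b$ distinct points of $S$ uniformly at random.
For $Q\in B$, the essential tangents at $Q$ of the planar arc $S/(B\setminus\{Q\})$
correspond to a nonempty subset $X_Q$ of the $t$ tangent hyperplanes through $B$. Apply the
Cauchy--Schwarz inequality to the function $\sum_{Q\in B}\mathbf 1_{X_Q}/|X_Q|$ on these
hyperplanes. Its values sum to $b$, so
\begin{equation}\label{eq:CS}
\frac{b^2}{t}\le\sum_{Q\in B}\frac1{|X_Q|}
+\sum_{\substack{P,Q\in B\\P\ne Q}}\frac{|X_P\cap X_Q|}{|X_P|\,|X_Q|}.
\end{equation}
We bound the expectation of each term on the right.

The arc $S/(B\setminus\{Q\})$ is obtained by $b-1$ successive projections from random points.
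At each step there are at least $q+3-t$ choices. By Lemma~\ref{lem:projection}, the result
lies on a conic with probability at most $(b-1)/(q+3-t)$. Otherwise $|X_Q|\gg\sqrt q$, by
Proposition~\ref{prop:planar}. Thus each term of the first sum has expectation
$O(b/q+1/\sqrt q)$.

For a term of the second sum, condition on $A=B\setminus\{P,Q\}$. Then $(P,Q)$ is a uniformly
random ordered pair of distinct points of the arc $S/A$ of $\PG(3,q)$. In the notation of
Proposition~\ref{prop:space} for this arc, $X_Q=X_{P,Q}$ and $X_P=X_{Q,P}$. So the term has
expectation $O(1/q)$.

Taking expectations in \eqref{eq:CS} and dividing by $b^2$, we obtain
\[
\frac1t=O\Bigl(\frac1{b\sqrt q}+\frac1q\Bigr).
\]
Since $b\ge k/3$, this is the required bound.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
We may assume $c_0\le1$. Put $c_1=c_0^2$. If $3\le k\le c_1q$, then $c_0\sqrt q\ge1$, and so
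$k\le c_0\min\{k\sqrt q,q\}$. An arc with at least $q+1$ points therefore satisfies the
hypothesis of Theorem~\ref{thm:stability}. It is contained in a normal rational curve, and
hence equals that curve.

The MDS conjecture is trivial for $k=2$. A counterexample in dimension $k\le q$ would give an
MDS code of length $q+2$ and dimension $k$. Its dual is an MDS code of the same length and of
dimension $q+2-k\ge2$. By what we have proved, both dimensions must exceed $c_1q$.
\end{proof}

\section*{Declaration on the use of AI}
This manuscript, including its proofs, was produced by an AI system. It has not been
independently refereed.

\begin{thebibliography}{99}
\bibitem{Ball} S.~Ball, On sets of vectors of a finite vector space in which every subset of
basis size is a basis, \emph{J. Eur. Math. Soc.} 14 (2012), 733--748.
\bibitem{BDB} S.~Ball and J.~De Beule, On sets of vectors of a finite vector space in which
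every subset of basis size is a basis II, \emph{Des. Codes Cryptogr.} 65 (2012), 5--14.
\bibitem{BL} S.~Ball and M.~Lavrauw, Planar arcs, \emph{J. Combin. Theory Ser. A} 160 (2018),
261--287.
\bibitem{BLsurvey} S.~Ball and M.~Lavrauw, Arcs in finite projective spaces, \emph{EMS Surv.
Math. Sci.} 6 (2019), 133--172.
\bibitem{Blokhuis} A.~Blokhuis, On the size of a blocking set in $\PG(2,p)$,
\emph{Combinatorica} 14 (1994), 111--114.
\bibitem{Csajbok} B.~Csajb\'ok, Functions determining $(q+3)/2$ directions over the finite
field with $q$ elements, arXiv preprint, October 2026.
\bibitem{ESZ} J.~S.~Ellenberg, J.~Solymosi, and J.~Zahl, New bounds on curve tangencies and
orthogonalities, \emph{Discrete Anal.} (2016), Paper No.~18.
\bibitem{FHT} J.~C.~Fisher, J.~W.~P.~Hirschfeld, and J.~A.~Thas, Complete arcs in planes of
square order, \emph{Ann. Discrete Math.} 30 (1986), 243--250.
\bibitem{HK} J.~W.~P.~Hirschfeld and G.~Korchm\'aros, On the embedding of an arc into a conic
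in a finite plane, \emph{Finite Fields Appl.} 2 (1996), 274--292.
\bibitem{KM} H.~Kaneta and T.~Maruta, An elementary proof and an extension of Thas' theorem on
$k$-arcs, \emph{Math. Proc. Cambridge Philos. Soc.} 105 (1989), 459--462.
\bibitem{PS} A.~Polishchuk and D.~A.~Spielman, Nearly-linear size holographic proofs, in
\emph{Proc. 26th ACM Symposium on Theory of Computing}, 1994, 194--203.
\bibitem{RL} R.~M.~Roth and A.~Lempel, On MDS codes via Cauchy matrices, \emph{IEEE Trans.
Inform. Theory} 35 (1989), 1314--1319.
\bibitem{Segre55a} B.~Segre, Ovals in a finite projective plane, \emph{Canad. J. Math.} 7
(1955), 414--416.
\bibitem{Segre55b} B.~Segre, Curve razionali normali e $k$-archi negli spazi finiti,
\emph{Ann. Mat. Pura Appl.} 39 (1955), 357--379.
\bibitem{Segre67} B.~Segre, Introduction to Galois geometries, \emph{Atti Accad. Naz. Lincei
Mem.} 8 (1967), 133--236.
\bibitem{SV} K.-O.~St\"ohr and J.~F.~Voloch, Weierstrass points and curves over finite fields,
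\emph{Proc. London Math. Soc.} 52 (1986), 1--19.
\bibitem{Thas} J.~A.~Thas, Normal rational curves and $k$-arcs in Galois spaces, \emph{Rend.
Mat.} (6) 1 (1968), 331--334.
\bibitem{Voloch90} J.~F.~Voloch, Arcs in projective planes over prime fields, \emph{J. Geom.}
38 (1990), 198--200.
\bibitem{Voloch91} J.~F.~Voloch, Complete arcs in Galois planes of non-square order, in
\emph{Advances in Finite Geometries and Designs}, Oxford University Press, 1991, 401--406.
\end{thebibliography}
\end{document}
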